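\documentclass{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{result}{Result}

\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Adet}{\mathcal{A}_{\mathrm{det}}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\disc}{disc}

\title{Deterministic Distributed Approximate Matching\\ in Sublogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Approximating a maximum matching is a basic task in distributed computing.
We study its \emph{deterministic} round complexity in the LOCAL model as a function of the number of vertices $n$.
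For every constant $\eps>0$, we compute a $(1+\eps)$-approximate maximum matching of any graph in $O(\log n/\log^2\log n)$ rounds.
This improves the $O(\log n)$ bound of Bourreau and Brandt~\cite{BB26} and equals the best randomized bound, due to Davies-Peck~\cite{DP26}.
It is also below the $\Omega(\log n/\log\log n)$ lower bound for deterministic maximal matching, so it separates the two problems.
For maximum weight matching, we obtain a deterministic $(1+\eps)$-approximation in $O(\log n/\log\log n)$ rounds.
Both results come from a black-box theorem: every randomized matching algorithm can be made deterministic, losing an $\eps$ fraction of the optimum, with $\tO(\log^{3/5} n)$ additional rounds in unweighted graphs and $\tO(\log^{2/3} n)$ additional rounds in weighted graphs.
The main step is a deterministic $O(r)$-round procedure that moves a fractional matching onto a subgraph of maximum degree $n^{O(1/r)}\log^2 n$.
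It builds on the universal tables of Brandt, Latypov, and Schneider~\cite{BLS26}.
\end{abstract}

\section{Introduction}

A matching in a graph $G=(V,E)$ is a set of pairwise disjoint edges.
It is an $\alpha$-approximation if its size, or its weight when edges are weighted, is at least a $1/\alpha$ fraction of the optimum.
In the LOCAL model, the vertices of $G$ must compute such a matching by exchanging messages with their neighbors in as few rounds as possible.
This problem has long been used to test how much randomness helps in distributed computing, and the local rounding method was first developed for it~\cite{HKP98,Fis20}.

With randomness, a maximal matching, and hence a $2$-approximation, can be found in $O(\log n)$ rounds~\cite{II86}.
Bar-Yehuda et al.~\cite{BCGS17} obtained a $(1+\eps)$-approximation in $O(\log\Delta/\log\log\Delta)$ rounds, where $\Delta$ is the maximum degree.
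Recently, Davies-Peck~\cite{DP26} obtained a $(2+\eps)$-approximation in $O(\log n/\log^2\log n)$ rounds.
Every constant approximation requires $\Omega(\sqrt{\log n/\log\log n})$ rounds~\cite{KMW16}.

Deterministic algorithms have been slower.
Fischer~\cite{Fis20} computes a constant approximation in $O(\log^2\Delta+\log^* n)$ rounds by rounding a fractional matching one bit at a time.
Ghaffari and Grunau combined rounding with clustering to reach $\tO(\log^{4/3}n)$ rounds~\cite{GG23}, and later $\tO(\log^{6/5}n)$ rounds~\cite{GG26}.
Bourreau and Brandt~\cite{BB26} then reached $O(\log n)$ rounds by solving a relaxation of maximal matching.
Both routes meet an obstacle near $\log n$.
A fractional matching can have $\Theta(\log n)$ bits to round.
Maximal matching needs $\Omega(\log n/\log\log n)$ deterministic rounds~\cite{BBH21}, and so does the relaxation used in~\cite{BB26}, by a result of~\cite{BO20}.

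This leads to the question that we study: \emph{Can a deterministic algorithm approximate a maximum matching in $o(\log n)$ rounds, and can it be as fast as the best randomized one?}

\subsection{Our contributions}

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|}
\hline
\multicolumn{4}{|c|}{Maximum cardinality matching}\\
\hline
Type & Approximation & Rounds & Reference\\
\hline
Randomized & $2+\eps$ & $O(\log n/\log^2\log n)$ & \cite{DP26}\\
Deterministic & $O(1)$ & $\tO(\log^{4/3}n)$ & \cite{GG23}\\
Deterministic & $1+\eps$ & $\tO(\log^{6/5}n)$ & \cite{GG26}\\
Deterministic & $12$ & $O(\log n)$ & \cite{BB26}\\
Deterministic & $1+\eps$ & $O(\log n/\log^2\log n)$ & This paper\\
\hline
\multicolumn{4}{|c|}{Maximum weight matching}\\
\hline
Randomized & $2+\eps$ & $O(\log n/\log\log n)$ & \cite{BCGS17}\\
Deterministic & $1+\eps$ & $\tO(\log^{2}n)$ & \cite{Har19}\\
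Deterministic & $2+\eps$ & $\tO(\log^{6/5}n)$ & \cite{GG26}\\
Deterministic & $1+\eps$ & $O(\log n/\log\log n)$ & This paper\\
\hline
\end{tabular}
\caption{LOCAL round complexities on general $n$-vertex graphs, for constant $\eps>0$.}
\label{table:previous}
\end{table}

We answer both parts of the question positively. Table~\ref{table:previous} compares our bounds with earlier ones.

\begin{result}[Theorem~\ref{thm:cardinality} rephrased]\label{result1}
For every constant $\eps>0$, a deterministic LOCAL algorithm computes a $(1+\eps)$-approximate maximum cardinality matching in $O(\log n/\log^2\log n)$ rounds.
\end{result}

To our knowledge, no deterministic $o(\log n)$-round algorithm was known for any constant approximation.
Result~\ref{result1} has the same round complexity as the randomized algorithm of~\cite{DP26}.
Together with~\cite{BBH21}, it shows that approximate matching is asymptotically easier than maximal matching for deterministic algorithms, as a function of $n$.

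\begin{result}[Theorem~\ref{thm:weighted} rephrased]\label{result2}
For every constant $\eps>0$, a deterministic LOCAL algorithm computes a $(1+\eps)$-approximate maximum weight matching in $O(\log n/\log\log n)$ rounds, for arbitrary positive weights.
\end{result}

This improves both the approximation and the round complexity of the weighted algorithm of~\cite{GG26}.
Results~\ref{result1} and~\ref{result2} follow from one general statement.

\begin{result}[Theorem~\ref{thm:derand} rephrased]\label{result3}
Suppose that a randomized $T$-round algorithm finds a matching whose expected value is a $\rho$ fraction of the optimum.
For every constant $\eps>0$, a deterministic algorithm attains a $\rho-\eps$ fraction of the optimum.
It takes $T+\tO(\log^{3/5}n)$ rounds in unweighted graphs and $T+\tO(\log^{2/3}n)$ rounds in weighted graphs.
\end{result}

So any future randomized speedup, down to these additive terms, also applies to deterministic algorithms.

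\section{Preliminaries}

\textbf{The LOCAL model.}
The input is a simple $n$-vertex graph $G=(V,E)$ with weights $w\colon E\to\mathbb{R}_{>0}$; in unweighted graphs, $w\equiv1$.
Vertices have distinct identifiers in $[N]=\{1,\dots,N\}$, where $N=n^{O(1)}$ is known to all of them.
We identify a vertex with its identifier, and we may increase $N$ to exceed any given constant.
In one round, each vertex sends a message to each neighbor.
Neither message size nor local computation is restricted.

\textbf{Notation.}
$\OPT$ is the maximum weight of a matching in $G$, and $\tO(f)$ stands for $f\cdot(\log f)^{O(1)}$.
For $x\in\mathbb{R}_{\ge0}^E$, let $x(v)=\sum_{e\ni v}x_e$ for a vertex $v$, let $x[U]=\sum_{e\subseteq U}x_e$ for a vertex set $U$, and let $w\cdot x=\sum_e w_ex_e$.
We call $x$ a \emph{fractional matching} if $x(v)\le1$ for all $v$.

\textbf{The matching polytope.}
The matching polytope is the convex hull of the indicator vectors of matchings.
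By Edmonds' theorem~\cite{Edm65}, a fractional matching $x$ lies in it if and only if $x[U]\le(|U|-1)/2$ for every vertex set $U$ of odd size.

\textbf{Known algorithms.}
We use the following results as black boxes. In each of them, $\eps>0$ is an arbitrary constant.

\begin{theorem}[\cite{GG26,Har19}]\label{thm:lowdeg}
Given an upper bound $\Delta$ on the maximum degree, deterministic LOCAL algorithms compute
\begin{itemize}
\item a $(1+\eps)$-approximate maximum cardinality matching in $O(\log^{3/2}\Delta\cdot\log^2\log\Delta+\sqrt{\log\Delta}\,\log^*n)$ rounds~\cite[Theorem~1.1]{GG26};
\item a $(1+\eps)$-approximate maximum weight matching in $\tO(\log^2\Delta+\log^*n)$ rounds, for any range of weights~\cite{Har19}.
\end{itemize}
\end{theorem}

\begin{theorem}[\cite{DP26}]\label{thm:dp}
A randomized LOCAL algorithm computes, with probability $1-o(1)$, a $(2+\eps)$-approximate maximum cardinality matching in $O(\log n/\log^2\log n)$ rounds.
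\end{theorem}

\begin{theorem}[\cite{FMU22}]\label{thm:fmu}
Suppose that a deterministic LOCAL algorithm computes an $O(1)$-approximate maximum cardinality matching in $T(n)$ rounds on all graphs with at most $n$ vertices.
Then a deterministic LOCAL algorithm computes a $(1+\eps)$-approximation in $O(T(n)+\log^*n)$ rounds.
\end{theorem}

\section{The base algorithm}
\label{sec:base}

A fractional matching can be made sparse by letting each vertex sample a few of its edges in proportion to their values; see, e.g.,~\cite{ACC18}.
This section gives a deterministic substitute for that sampling step.
Sections~\ref{sec:derand} and~\ref{sec:apps} apply it to matchings.

A \emph{request} $a$ is a probability distribution $p_a$ on the neighbors of some vertex, called its \emph{host}.
Each vertex knows the requests that it hosts, and it hosts at most $N$ of them.
Hence requests have distinct names in $[N]^2$.
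We want to replace each $p_a$ by a distribution $q_a$ of small support, so that no group of requests sends much more mass to a group of vertices than it did before.
Precisely, for a given $\gamma>0$ we want
\begin{equation}\label{eq:goal}
\sum_{a\in A}\bigl(q_a(B)-p_a(B)\bigr)\le\gamma\,(|A|+|B|)
\qquad\text{for all sets $A$ of requests and $B\subseteq V$.}
\end{equation}

Following~\cite{BLS26}, we give every possible name a long list of candidate seeds, fixed before the graph is known.
The requests then communicate to decide which candidates to avoid.

Fix an integer $r\ge1$ and $\gamma\in[1/N,1]$, and assume $N\ge8$. Set
\[
K=(2N^2)^{1/r},\qquad \eta=\frac{\gamma}{2K},\qquad P=\left\lceil\frac{5\ln N}{\eta^2}\right\rceil,\qquad Q=2N^2,\qquad L=N^7 .
\]
An \emph{instance} $I$ consists of a set of names in $[N]^2$ and, for each name $a$ in this set, a distribution $\bar p_a$ on $[N]$ whose values are multiples of $1/Q$.
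The number of instances is at most $(Q+1)^{N^3}<2^{N^4}$.
Let $\phi_a\colon[Q]\to[N]$ be the nondecreasing map that takes each value $v$ exactly $Q\bar p_a(v)$ times.
A \emph{seed} is a sequence $\sigma\in[Q]^P$.
It defines the empirical distribution $q_{a,\sigma}$ of $\phi_a(\sigma_1),\dots,\phi_a(\sigma_P)$.

A \emph{table} $\tau$ stores a seed $\tau(a,j)$ in each \emph{cell} $(a,j)\in[N]^2\times[L]$.
The cells $(a,\cdot)$ form the \emph{row} of $a$.
Consider a triple $(A,j,B)$, where $A$ is a nonempty set of names of $I$, $j\colon A\to[L]$, and $B\subseteq[N]$.
The cells of this triple are $(a,j(a))$ for $a\in A$.
The triple is a \emph{violation} in $I$ if
\[
\sum_{a\in A}\bigl(q_{a,\tau(a,j(a))}(B)-\bar p_a(B)\bigr)>\eta\,(|A|+|B|).
\]

We need two lemmas.
The first adapts the table argument of~\cite{BLS26} and shows that a few cells meet all violations.

\begin{lemma}[Table existence]\label{lemma:table}
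There is a table $\tau$, depending only on $N$, $r$ and $\gamma$, with the following property.
For every instance $I$ there is a set of cells $Z(I)$ that has fewer than $N^4$ cells in each row and contains a cell of every violation in $I$.
\end{lemma}
\begin{proof}
Fill all cells with independent uniform seeds, and fix an instance $I$.
Consider a triple $(A,j,B)$ with $|A|=s\ge1$ and $|B|=t$.
The quantity $P\sum_{a\in A}q_{a,\tau(a,j(a))}(B)$ is a sum of $Ps$ independent indicator variables, and its mean is $P\sum_{a\in A}\bar p_a(B)$.
By Hoeffding's inequality, the triple is a violation with probability at most
\[
\exp\left(-\frac{2P^2\eta^2(s+t)^2}{Ps}\right)\le\exp\bigl(-2P\eta^2(s+t)\bigr)\le N^{-10(s+t)}.
\]
There are at most $(N^2L)^sN^t=N^{9s+t}$ triples with these sizes.
So the sum of the violation probabilities over all triples is at most
\[
\sum_{s\ge1}N^{-s}\sum_{t\ge0}N^{-9t}\le\frac12 .
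\]
Triples with pairwise disjoint sets of cells are violations independently of each other.
Summing over all $k$-tuples of such triples, the probability that $I$ has $k$ violations with pairwise disjoint cells is at most $2^{-k}$.
Take $k=N^4$.
Since there are fewer than $2^{N^4}$ instances, there is a table for which no instance has $N^4$ such violations.

Fix this table.
For an instance $I$, take a maximal family of violations with pairwise disjoint cells, and let $Z(I)$ be the union of their cells.
By maximality, every violation has a cell in $Z(I)$.
The family has fewer than $N^4$ members, and each member has at most one cell in each row.
\end{proof}

All vertices use the lexicographically first such table and the lexicographically first valid set $Z(I)$.
They find both without communication.
The second lemma is a form of the classical ball-growing argument~\cite{Awe85}.

\begin{lemma}[Covering by small balls]\label{lemma:balls}
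Let $F$ be a bipartite graph with at most $2N^2$ nodes, and let $R$ be a set of its nodes.
There are sets $R_1,\dots,R_m\subseteq R$ such that:
\begin{itemize}
\item each $R_i$ lies in a ball of radius $r$ in $F$;
\item each edge of $F[R]$ belongs to exactly one of the induced graphs $F[R_i]$;
\item $\sum_i|R_i|\le K|R|$.
\end{itemize}
\end{lemma}
\begin{proof}
Start with $R'=R$.
While $R'$ is nonempty, pick $c\in R'$, and let $S_\ell$ be the ball of radius $\ell$ around $c$ in $F[R']$.
Some $\ell\in\{0,\dots,r-1\}$ satisfies $|S_{\ell+1}|\le K|S_\ell|$, because otherwise $|S_r|>K^r=2N^2$.
Output $S_{\ell+1}$ as the next set $R_i$, and delete $S_\ell$ from $R'$.

The first property is immediate.
The deleted sets partition $R$, which gives the third.
Since $F$ is bipartite, the layer $S_{\ell+1}\setminus S_\ell$ spans no edge.
Thus the edges of $F[S_{\ell+1}]$ are exactly the edges of $F[R']$ with an endpoint in $S_\ell$.
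These are the edges that leave $F[R']$ in this step, which gives the second property.
\end{proof}

The \emph{request graph} $F$ has the requests on one side and $V$ on the other.
It has an edge between $a$ and $v$ when $p_a(v)>0$.
It has at most $N^2+N\le2N^2$ nodes.
Each request is simulated by its host, so one round on $F$ takes one round on $G$.

\begin{algorithm}[H]
\caption{Deterministic sampling}
\label{alg:base}
\textbf{Input:} a set of requests, an integer $r\ge1$, and $\gamma\in[1/N,1]$
\begin{algorithmic}[1]
\State Each request $a$ rounds every value of $p_a$ up or down to an adjacent multiple of $1/Q$, keeping the sum equal to $1$ and leaving multiples of $1/Q$ unchanged. Call the result $\bar p_a$.\label{line:round}
\State Each node $c$ of $F$ gathers the instance $I_c$ formed by the requests within distance $r$ of $c$.\label{line:gather}
\State Each node $c$ sends $Z(I_c)$ to the requests of $I_c$.\label{line:send}
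\State Each request $a$ picks the smallest $j(a)\in[L]$ such that $(a,j(a))$ is in none of the sets it received.\label{line:pick}
\State \Return $q_a=q_{a,\tau(a,j(a))}$ for each request $a$
\end{algorithmic}
\end{algorithm}

\subsection{Comparison to prior work}

Brandt, Latypov, and Schneider~\cite{BLS26} introduced universal tables in their $O(\log n\log^2\log n)$-round maximal matching algorithm.
Discarding a maximal disjoint family of bad selections, and avoiding the discarded cells of all nearby balls, are their ideas.
They use them to compute preference lists with a constant-factor guarantee.
They pass from balls to the whole graph with a constant loss, using balls of radius $O(\log n)$.

We instead ask the table for the bound~\eqref{eq:goal}, which has two useful features.
It holds for arbitrary distributions, so we can sample from a fractional matching that has already been computed, and a constant number of sampling steps suffices.
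Its left side is also a sum over edges, so it adds up exactly over the pieces in Lemma~\ref{lemma:balls}.
Balls of radius $r$ then lose a factor $K=n^{O(1/r)}$, which we recover by taking $K^2$ times more samples.
This is what allows $r$ to be much smaller than $\log n$.

Reducing the degree first and rounding afterwards is also the plan of~\cite{GG23,GG26}.
Those algorithms compute a clustering of the graph.
Our algorithm never computes one, since the balls of Lemma~\ref{lemma:balls} appear only in the analysis.

\subsection{Analysis of Algorithm~\ref{alg:base}}

\begin{theorem}\label{thm:sample}
Algorithm~\ref{alg:base} is deterministic and takes $O(r)$ rounds.
Each $q_a$ is supported on at most $P=O(\gamma^{-2}N^{4/r}\log N)$ vertices of $\supp p_a$, and~\eqref{eq:goal} holds.
More generally, for all sets $A$ of requests, all $B\subseteq V$, and all numbers $m_a\in[0,1]$,
\begin{equation}\label{eq:mass}
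\sum_{a\in A}m_a\bigl(q_a(B)-p_a(B)\bigr)\le\gamma\Bigl(\sum_{a\in A}m_a+|B|\Bigr).
\end{equation}
\end{theorem}
\begin{proof}
Line~\ref{line:round} is possible because the fractional parts of the numbers $Qp_a(v)$ sum to an integer, which is at most the number of nonzero fractional parts.
Line~\ref{line:pick} is possible because a request receives at most $2N^2$ sets, and together they contain fewer than $2N^6<L$ cells of its row.
Only Lines~\ref{line:gather} and~\ref{line:send} communicate, and each takes $O(r)$ rounds.
The claim about supports follows from the definitions of $\bar p_a$ and $q_{a,\sigma}$.

Define
\[
\disc(A,B)=\sum_{a\in A}\sum_{v\in B}\bigl(q_a(v)-\bar p_a(v)\bigr).
\]
Suppose first that all requests of $A$ are within distance $r$ of a node $c$.
Then they belong to $I_c$, and none of their chosen cells lies in $Z(I_c)$.
By Lemma~\ref{lemma:table}, these cells and $B$ do not form a violation in $I_c$.
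So $\disc(A,B)\le\eta(|A|+|B|)$, and this also holds when $A$ is empty.

Now let $A$ and $B$ be arbitrary, and apply Lemma~\ref{lemma:balls} with $R=A\cup B$.
A pair $(a,v)$ contributes to $\disc(A,B)$ only if it is an edge of $F[R]$.
Therefore
\[
\disc(A,B)=\sum_i\disc(A\cap R_i,B\cap R_i)\le\eta\sum_i|R_i|\le\eta K|R|=\frac\gamma2\,(|A|+|B|).
\]
In addition, $\bar p_a(B)-p_a(B)\le N/Q\le\gamma/2$ for every request $a$.
Adding these bounds proves~\eqref{eq:goal}.

For~\eqref{eq:mass}, apply~\eqref{eq:goal} to $\{a\in A:m_a>t\}$ and $B$, and integrate over $t\in[0,1]$.
\end{proof}

\section{Derandomization in $\tO(\log^{3/5}n)$ additional rounds}
\label{sec:derand}

We now use Algorithm~\ref{alg:base} to derandomize an arbitrary matching algorithm.
The probability that a $T$-round algorithm selects an edge depends only on the $T$-hop neighborhoods of its endpoints.
These probabilities can therefore be computed deterministically, a standard observation (see, e.g.,~\cite{KMW16}).
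They form a point of the matching polytope, and our task is to round that point.

\subsection{Our approach}

We move the point onto a subgraph of small maximum degree and then apply Theorem~\ref{thm:lowdeg}.
Algorithm~\ref{alg:sparse} does half of this work.
Given an orientation of the edges, it makes all out-degrees small.
A second run with the opposite orientation makes all in-degrees small.

Each vertex groups its outgoing edges by weight and resamples each group, keeping the total value of the group unchanged.
This preserves both the objective and the outgoing load of every vertex.
Incoming loads may grow, so each vertex removes any excess, starting from its lightest incoming edges.
Inequality~\eqref{eq:mass} shows that little is removed.

\begin{algorithm}[H]
\caption{Reduces the out-degree of a fractional matching}
\label{alg:sparse}
\textbf{Input:} a fractional matching $x$, weights $w$, an orientation of $E$, and parameters $r$ and $\gamma$
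\begin{algorithmic}[1]
\For{each vertex $u$ and each weight $\omega$ of an edge of $\supp x$ leaving $u$}
  \State Create a request $a$ hosted by $u$. Let $E_a$ be the edges of $\supp x$ of weight $\omega$ leaving $u$.
  \State $m_a\gets\sum_{e\in E_a}x_e$, and $p_a(v)\gets x_{uv}/m_a$ for each $uv\in E_a$
\EndFor
\State Run Algorithm~\ref{alg:base} to obtain the distributions $q_a$.
\State $y_e\gets m_aq_a(v)$ for each edge $e\in E_a$ with head $v$, and $y_e\gets0$ outside $\supp x$
\For{each vertex $v$}
  \State $b\gets\gamma+\sum_{e\text{ enters }v}x_e$
  \For{each edge $e$ entering $v$, in order of nonincreasing weight}
     \State $z_e\gets\min(y_e,b)$, and $b\gets b-z_e$
  \EndFor
\EndFor
\State \Return $x'=z/(1+\gamma)$
\end{algorithmic}
\end{algorithm}

\subsection{Analysis of Algorithm~\ref{alg:sparse}}

\begin{lemma}\label{lemma:onesided}
Suppose that the edges of $\supp x$ at each vertex have at most $W$ distinct weights.
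Algorithm~\ref{alg:sparse} takes $O(r)$ rounds and returns a fractional matching $x'$ with the following properties.
\begin{itemize}
\item \textbf{Sparsity.} $\supp x'\subseteq\supp x$, and at most $PW$ edges of $\supp x'$ leave each vertex.
\item \textbf{Small increase.} $x'_e\le x_e+2\gamma$ for every edge $e$.
\item \textbf{Small loss.} $w\cdot x'\ge(1-2\gamma)\,w\cdot x$.
\end{itemize}
\end{lemma}
\begin{proof}
Each vertex hosts at most $\min(W,N)$ requests, and $m_a\le1$ for all $a$.
The round bound and the sparsity follow from Theorem~\ref{thm:sample}.

Every request satisfies $\sum_{e\in E_a}y_e=m_a=\sum_{e\in E_a}x_e$, and $z\le y$.
So the sum of $z$ over the edges leaving a vertex is at most the corresponding sum of $x$.
The sum of $z$ over the edges entering it exceeds the corresponding sum of $x$ by at most $\gamma$.
Hence $z(v)\le1+\gamma$, and $x'$ is a fractional matching.

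Let $e\in E_a$ have head $v$.
Inequality~\eqref{eq:goal} with $A=\{a\}$ and $B=\{v\}$ gives $q_a(v)\le p_a(v)+2\gamma$.
Thus $x'_e\le y_e\le x_e+2\gamma$.

It remains to bound the loss.
Fix $t>0$.
Let $E_t$ be the set of edges of weight at least $t$, and let $A$ be the set of requests with $E_a\subseteq E_t$.
Let $X_v$, $Y_v$ and $Z_v$ be the sums of $x$, $y$ and $z$ over the edges of $E_t$ that enter $v$.
Vertex $v$ processes these edges before its other incoming edges, and its initial budget $b$ is at least $X_v+\gamma$.
Therefore $Y_v-Z_v\le\max(0,Y_v-X_v-\gamma)$.
Let $B=\{v:Y_v>X_v+\gamma\}$. By~\eqref{eq:mass},
\[
\sum_{v}(Y_v-Z_v)\le\sum_{v\in B}(Y_v-X_v-\gamma)
=\sum_{a\in A}m_a\bigl(q_a(B)-p_a(B)\bigr)-\gamma|B|
\le\gamma\sum_{a\in A}m_a .
\]
Since $\sum_vY_v=\sum_{a\in A}m_a=\sum_{e\in E_t}x_e$, this gives
\[
\sum_{e\in E_t}z_e\ge(1-\gamma)\sum_{e\in E_t}x_e .
\]
Integrating over $t>0$ yields $w\cdot z\ge(1-\gamma)\,w\cdot x$.
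The claim follows from $(1-\gamma)/(1+\gamma)\ge1-2\gamma$.
\end{proof}

The small increase property lets us control the odd-set constraints.
So we do not lose the integrality gap of fractional matchings in nonbipartite graphs.

\begin{lemma}[Sparsifier]\label{lemma:sparsifier}
Let $\eps\in(0,1)$, $N\ge128/\eps^2$, and $r\ge1$.
Suppose that $x$ lies in the matching polytope and that each vertex knows $x$ on its edges.
In $O(r)$ deterministic rounds, one can compute a subgraph $H$ of maximum degree $O(\eps^{-5}N^{4/r}\log^2N)$ that contains a matching of weight at least $w\cdot x-\eps\,\OPT$.
\end{lemma}
\begin{proof}
Let $\delta=\eps/4$ and $\gamma=\delta^2/8$, so that $\gamma\ge1/N$.

Obtain $x^0$ from $x$ by zeroing each edge $e$ that shares an endpoint with an edge of weight more than $N^2w_e$.
Such an edge has $w_e\le\OPT/N^2$, and $\sum_ex_e\le N$.
So $w\cdot x^0\ge w\cdot x-\delta\,\OPT$.
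Obtain $\hat w$ by rounding each weight down to a power of $1+\delta$.
At each vertex, the weights $w$ on $\supp x^0$ are within a factor $N^2$ of each other.
Hence $\hat w$ takes at most $W=O(\delta^{-1}\log N)$ values on these edges.

Orient each edge toward its larger identifier, and run Algorithm~\ref{alg:sparse} on $x^0$ and $\hat w$ to get $x^1$.
Reverse the orientation, and run it on $x^1$ and $\hat w$ to get $x^2$.
Let $H$ consist of the edges of $\supp x^2$.
By Lemma~\ref{lemma:onesided}, $H$ has maximum degree at most $2PW$, which is the stated bound.
The same lemma shows that $x^2$ is a fractional matching with
\[
x^2_e\le x_e+4\gamma\quad\text{for all }e,
\qquad\text{and}\qquad
\hat w\cdot x^2\ge(1-4\gamma)\,\hat w\cdot x^0 .
\]

We claim that $x^2/(1+\delta)$ lies in the matching polytope of $H$.
Let $U$ be a vertex set of odd size.
If $|U|\ge1+1/\delta$, then
\[
x^2[U]\le\frac{|U|}2\le(1+\delta)\,\frac{|U|-1}2 .
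\]
Otherwise $|U|\le2/\delta$, so $4\gamma|U|\le\delta$ and
\[
x^2[U]\le x[U]+4\gamma\binom{|U|}2\le(1+4\gamma|U|)\,\frac{|U|-1}2\le(1+\delta)\,\frac{|U|-1}2 .
\]
Edmonds' theorem proves the claim.
It follows that $H$ has a matching of weight at least
\[
\frac{\hat w\cdot x^2}{1+\delta}\ge\frac{1-4\gamma}{(1+\delta)^2}\;w\cdot x^0\ge(1-3\delta)\,w\cdot x^0\ge w\cdot x-4\delta\,\OPT,
\]
where the last step uses $w\cdot x^0\le w\cdot x\le\OPT$.
\end{proof}

\begin{theorem}\label{thm:derand}
Let $\cA$ be a randomized LOCAL algorithm that takes $T$ rounds and always outputs a matching $M$.
For every constant $\eps\in(0,1)$, there is a deterministic LOCAL algorithm that, on every input, outputs a matching of weight at least $\E[w(M)]-\eps\,\OPT$.
It takes $T+O(\log^{3/5}n\cdot(\log\log n)^{4/5})$ rounds in unweighted graphs and $T+\tO(\log^{2/3}n)$ rounds in weighted graphs.
\end{theorem}
\begin{proof}
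We call the deterministic algorithm $\Adet$.

\paragraph{Algorithm description.}
Each vertex gathers its $(T+1)$-hop neighborhood and computes $x_e=\Pr[e\in M]$ for each of its edges.
The vertices apply Lemma~\ref{lemma:sparsifier} to $x$ with accuracy $\eps/2$ and obtain $H$.
They then run the relevant algorithm of Theorem~\ref{thm:lowdeg} on $H$ with accuracy $\eps/2$, and output its matching.

\paragraph{Algorithm round complexity.}
Computing $H$ takes $T+O(r)$ rounds.
The vertices know a bound $\Delta$ on its maximum degree with $\log\Delta=O(\frac{\log n}{r}+\log\log n)$.
In unweighted graphs, take $r=\lceil\log^{3/5}N\cdot(\log\log N)^{4/5}\rceil$.
The last step then takes $O\bigl((\frac{\log n}{r})^{3/2}\log^2\log n\bigr)=O(r)$ rounds.
In weighted graphs, take $r=\lceil\log^{2/3}N\rceil$.
The last step then takes $\tO\bigl((\frac{\log n}{r})^2\bigr)=\tO(r)$ rounds.

\paragraph{Algorithm approximation.}
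The vector $x$ is the expected indicator vector of a matching.
So it lies in the matching polytope, and $w\cdot x=\E[w(M)]$.
Passing to $H$ loses at most $\frac\eps2\OPT$.
The last step loses at most an $\eps/2$ fraction of the optimum of $H$, which is again at most $\frac\eps2\OPT$.
\end{proof}

\emph{Remark.}
The same proof rounds any given point of the matching polytope.
In a $d$-regular graph, the vector with all entries $1/(d+1)$ is such a point by Vizing's theorem, and its size is $\frac{d}{d+1}\cdot\frac n2$.
We can use this point when $d\ge1/\eps$, and Theorem~\ref{thm:lowdeg} otherwise.
So unweighted regular graphs admit a deterministic $(1+O(\eps))$-approximation in $\tO(\log^{3/5}n)$ rounds.

\section{Sublogarithmic deterministic algorithms}
\label{sec:apps}

It remains to apply Theorem~\ref{thm:derand} to fast randomized algorithms.

\subsection{Maximum cardinality matching}

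\begin{theorem}\label{thm:cardinality}
For every constant $\eps>0$, there is a deterministic LOCAL algorithm that computes a $(1+\eps)$-approximate maximum cardinality matching in $O(\log n/\log^2\log n)$ rounds.
\end{theorem}
\begin{proof}
View $G$ as an $N$-vertex graph by adding isolated vertices, and run the algorithm of Theorem~\ref{thm:dp} with approximation factor $3$.
Stop it after its stated number of rounds.
Then discard every selected edge on which the endpoints disagree or that meets another selected edge.
The output is now always a matching, and successful runs are unchanged.
For $N$ larger than a constant, the success probability is at least $3/4$, so the expected size is at least $\OPT/4$.

Theorem~\ref{thm:derand} with accuracy $1/20$ gives a deterministic $5$-approximation in
\[
O(\log n/\log^2\log n)+\tO(\log^{3/5}n)=O(\log n/\log^2\log n)
\]
rounds.
Theorem~\ref{thm:fmu} improves the factor to $1+\eps$.
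\end{proof}

\subsection{Maximum weight matching}

Here we need a randomized $(1+\eps)$-approximation that takes $o(\log n)$ rounds.
A guarantee in expectation is enough, and it follows from known techniques: multiplicative bids~\cite{BCS17,BEKS23}, weight classes~\cite{LPR09}, and short augmentations~\cite{PS04,LPP15,Har19}.
We include the proofs for completeness.

\begin{lemma}\label{lemma:hyper}
Let $f$ be a constant.
Consider at most $N^{2f}$ hyperedges with positive weights.
Suppose that each is a connected set of at most $f$ vertices of $G$ and is known to its members.
In $O(\log n/\log\log n)$ rounds, a randomized algorithm finds disjoint hyperedges whose expected weight is at least a $\beta=1/(16f^2(2f+1))$ fraction of the maximum possible.
\end{lemma}
\begin{proof}
One round of communication within all hyperedges takes $O(f)$ rounds on $G$.

We first ignore the weights.
Let $\kappa=\lceil\sqrt{\log N}\rceil$.
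Each hyperedge $e$ starts with value $x_e=0$ and bid $b_e=N^{-2f}$.
A vertex is \emph{tight} if $x(v)\ge1$, and a hyperedge is \emph{live} if it has no tight vertex.
In one step, let $s(v)$ be the sum of the bids of the live hyperedges at $v$.
Each live hyperedge adds its bid to its value.
If $s(v)\le1/\kappa$ for all its vertices $v$, it then multiplies its bid by $\kappa$.

By induction, $s(v)\le1$ at all times, so $x(v)\le2$.
A bid is multiplied at most $2f\log_\kappa N$ times.
In every other step in which $e$ is live, $x(v)$ grows by more than $1/\kappa$ for some $v\in e$.
This happens at most $f\kappa$ times.
So no hyperedge is live after $O(\log n/\log\log n)$ steps.
At that point the tight vertices meet every hyperedge, and there are at most $f\sum_ex_e$ of them.
Hence $\sum_ex_e\ge\nu/f$, where $\nu$ is the largest number of disjoint hyperedges.

Mark each hyperedge independently with probability $x_e/(4f)$, and keep it if it meets no other marked hyperedge.
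A marked hyperedge is kept with probability at least $1-2f/(4f)=1/2$.
So the expected number of kept hyperedges is at least $\nu/(8f^2)$.

To handle weights, let $c=2f+1$, and let class $i$ contain the hyperedges with weight in $[c^i,c^{i+1})$.
Run the procedure above in all classes in parallel, and let $M_i$ be its output in class $i$.
Then $\E[\sum_ic^i|M_i|]$ is at least a $1/(8f^2c)$ fraction of the maximum weight.
Output each hyperedge of each $M_i$ that meets no hyperedge of any $M_j$ with $j>i$.
These hyperedges are disjoint.

Give every other hyperedge of $\bigcup_iM_i$ a parent, namely a hyperedge of a higher $M_j$ that meets it.
This defines a forest whose roots are the output.
Assign the value $c^i$ to each hyperedge of $M_i$.
A hyperedge has at most $f$ children in each lower class.
By induction, a subtree rooted in class $j$ has total value at most $c^j+f\sum_{i<j}2c^i=2c^j$.
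So the output has weight at least $\frac12\sum_ic^i|M_i|$.
\end{proof}

\begin{theorem}\label{thm:weighted}
For every constant $\eps>0$, there is a deterministic LOCAL algorithm that computes a $(1+\eps)$-approximate maximum weight matching in $O(\log n/\log\log n)$ rounds.
\end{theorem}
\begin{proof}
Assume $\eps\le1$, and let $k=\lceil6/\eps\rceil$ and $f=4k+2$.

\paragraph{Algorithm description.}
For a matching $M$, an \emph{augmentation} is a path or cycle $C$ with at most $f$ vertices such that the symmetric difference $M\triangle C$ is a matching heavier than $M$.
Its \emph{gain} is $w(M\triangle C)-w(M)$.
There are at most $N^{2f}$ augmentations.
Vertex-disjoint augmentations can be applied together, and their gains add up.

Start from $M=\emptyset$.
In each phase, apply Lemma~\ref{lemma:hyper} to the augmentations, weighted by their gains, and apply the selected ones to $M$.
Let $\cA$ be the randomized algorithm that runs $\lceil\beta^{-1}\ln k\rceil$ phases.
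Our algorithm is obtained from $\cA$ by Theorem~\ref{thm:derand} with accuracy $1/k$.

\paragraph{Algorithm round complexity.}
The number of phases is constant, so $\cA$ takes $O(\log n/\log\log n)$ rounds.
Derandomization adds $\tO(\log^{2/3}n)$ rounds.

\paragraph{Algorithm approximation.}
Let $M^*$ be a maximum weight matching.
The components of $M\triangle M^*$ are alternating paths and cycles.
In each component with more than $k$ edges of $M^*$, number these edges consecutively, and delete those in the lightest residue class modulo $k$.
The deleted edges weigh at most $\OPT/k$ in total.

The remaining pieces are vertex-disjoint.
Each has at most $2k$ edges of $M^*$, and hence at most $f$ vertices.
Each piece $C$ contains every edge of $M$ that touches one of its $M^*$-edges, so $M\triangle C$ is a matching.
The weight changes of the pieces sum to at least
\[
\Gamma=(1-1/k)\,\OPT-w(M).
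\]
The pieces with a positive change are therefore disjoint augmentations of total gain at least $\Gamma$.

By Lemma~\ref{lemma:hyper}, the conditional expectation of $\Gamma$ after a phase is at most $(1-\beta)\Gamma$.
After the last phase, $\E[\Gamma]\le\OPT/k$, and so $\E[w(M)]\ge(1-2/k)\OPT$.
The deterministic algorithm thus outputs a matching of weight at least $(1-3/k)\OPT\ge\OPT/(1+\eps)$.
\end{proof}

\section{Conclusion and future work}

We gave deterministic sublogarithmic LOCAL algorithms for $(1+\eps)$-approximate maximum cardinality and maximum weight matching.
For cardinality matching, the best known deterministic and randomized bounds in terms of $n$ now coincide.
Moreover, randomness can save at most $\tO(\log^{3/5}n)$ rounds for this problem, up to an arbitrarily small loss in the approximation.

Several questions remain open.
First, we do not determine the complexity of approximate matching itself.
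The gap between $\Omega(\sqrt{\log n/\log\log n})$ and $O(\log n/\log^2\log n)$ remains, even for randomized algorithms.
Second, Algorithm~\ref{alg:base} uses large messages and exhaustive search.
Is there a sublogarithmic deterministic algorithm with $O(\log n)$-bit messages, or with polynomial-time local computation?
Third, can a maximal matching be computed deterministically in $O(\log n/\log\log n)$ rounds, which would match the lower bound of~\cite{BBH21}?

\end{document}
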